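\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\title{Linking numbers and quadratic base change for torsion classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dep}{\mathrm{dp}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

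\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
Let $F$ be one of the five Euclidean imaginary quadratic fields and let $E$ be any quadratic extension of $F$. Torsion classes in the homology of the Bianchi groups of $F$ should have a base change to the arithmetic lattices in $\PGL_2(\C)\times\PGL_2(\C)$ attached to $E$. We prove this, compatibly with Hecke operators, for torsion eigenclasses of multiplicity one and of characteristic $\ell\geq 11$ prime to the level, whose Galois representation stays irreducible over $E$. Over the other imaginary quadratic fields we obtain the transfer for a positive proportion of the extensions $E$.

The proof rests on an identity between linking numbers in dimensions $3$ and $6$, and on a simultaneous non-vanishing theorem for modular symbols modulo $\ell$.
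\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Base change over $\Z$}
Arithmetic hyperbolic $3$-manifolds have a great deal of torsion in their homology \cite{BV,Sengun}, often at large and sporadic primes. Lattices in $\SL_2(\C)\times\SL_2(\C)$ should have much less. Bergeron and Lipnowski \cite{BL} nevertheless found sequences of such lattices whose torsion is exponentially large in the square root of the covolume, and they attributed these classes to a conjectural base change transfer over $\Z$. Does this transfer exist?

The evidence in \cite{BL}, and in Lipnowski's paper \cite{Lip}, comes from the equivariant Cheeger--M\"uller theorem. Like the results of Calegari and Venkatesh \cite{CV} on the Jacquet--Langlands correspondence, it compares the \emph{orders} of homology groups and does not follow Hecke eigenvalues. Treumann and Venkatesh \cite{TV} do follow the eigenvalues, by Smith theory, but only in characteristic equal to the degree of the extension. Quadratic base change for Bianchi eigenclasses in odd characteristic was conjectured, and tested numerically, by Jones and \c{S}eng\"un \cite{JS}. Our purpose is to prove it for classes of multiplicity one.

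\subsection{Statement of results} \label{hyp}
Let $F\subset\C$ be an imaginary quadratic field and $E/F$ a quadratic extension. Write $G=\PGL_2$, and let $\A_L$ denote the \emph{finite} adeles of $L=F$ or $E$. To a compact open subgroup $K\subset G(\A_L)$ corresponds the orbifold
$$Y_L(K)=G(L)\backslash X_L\times G(\A_L)/K,\qquad X_F=\mathbb H^3,\quad X_E=\mathbb H^3\times\mathbb H^3 .$$
For a finite set $S$ of primes of $F$, let $\T_L^S$ be the polynomial ring over $\Z$ in the standard Hecke operators at the primes of $L$ not above $S$. If $S$ contains the primes ramified in $E$, base change is the homomorphism $\BC:\T_E^S\to\T_F^S$ given, for $v'\mid v$, by
$$\BC(T_{v'})=T_v\quad (v\text{ split}),\qquad \BC(T_{v'})=T_v^2-2q_v\quad(v\text{ inert}),$$
where $q_v$ is the norm of $v$.

Fix a prime number $\ell$ and an ideal $\n$ of $F$, and let $S_0$ be the set of primes dividing $\ell\n$. Put $Y=Y_F(K_0(\n))$ and $H=H_1(Y,\Z)$. Let $\m\subset\T_F^{S_0}$ be a maximal ideal of residue characteristic $\ell$ with $H_\m\neq0$, and let $\mathbf T_\m$ be the image of $\T_F^{S_0}$ in $\mathrm{End}(H_\m)$. By Scholze \cite[Corollary 5.4.3]{Scholze} there is a semisimple representation $\rho_\m:\Gal(\overline F/F)\to\GL_2(\overline{\mathbb F}_\ell)$ in which the Frobenius at $v$ has characteristic polynomial $X^2-T_vX+q_v$ mod $\m$, for almost all $v$. We assume that:
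\begin{enumerate}
\item $\ell$ is prime to $\n$;
\item $H_\m$ is finite, and $H/\m H$ has dimension one over $\T_F^{S_0}/\m$;
\item the restriction of $\rho_\m$ to $\Gal(\overline F/E)$ is irreducible.
\end{enumerate}

\begin{thm} \label{T:main}
Let $F=\Q(\sqrt{-d})$ with $d\in\{1,2,3,7,11\}$, let $E/F$ be any quadratic extension, and let $\ell\geq 11$. Under the hypotheses (1)--(3), there are a finite set $S\supset S_0$ and a level $K_E$, maximal outside $S$, such that the ideal $\m_E=\BC^{-1}(\m)$ of $\T^S_E$ lies in the support of $H_*(Y_E(K_E),\Z)$.

More precisely, if $t\in\T_E^S$ annihilates $H_3(Y_E(K_E),\Z)$ and $t'\in\T_E^S$ annihilates $H_2(Y_E(K_E),\Q)$, then $\BC(tt')=0$ in $\mathbf T_\m$.
\end{thm}

When this conclusion holds we say that $\m$ \emph{transfers} to $E$. The second assertion implies the first, and it is a statement over $\Z$: unless $\m_E$ occurs in characteristic zero at level $K_E$, the map $\BC$ descends to a homomorphism from the Hecke algebra of $H_3(Y_E(K_E),\Z)$ to the finite ring $\mathbf T_\m$.

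\medskip
\noindent
{\it Example.} Suppose that $H$ is finite and that $\ell$ divides $|H|$ exactly once. Then there is a single ideal $\m$ above $\ell$, and (2) holds. If $\ell\geq11$ is prime to $\n$ and $\rho_\m$ is neither reducible nor dihedral, the theorem transfers $\m$ to every quadratic extension of the Euclidean field $F$. These five fields are those of the computations in \cite{Sengun,CD}. To give an idea of the primes that appear, \cite{CD} finds torsion of characteristic $1481759$ over $\Q(\sqrt{-7})$ at a level of norm $547$.

\medskip

Now let $F$ be any imaginary quadratic field. Choose a prime $p$ that splits in $F$ and a prime $\p\mid p$. The Galois group $\mathcal G$ of the maximal abelian extension of $F$ unramified outside $\p$ is the product of $\Z_p$ and a finite group. Let $\tau$ be the order of that finite group.

\begin{thm} \label{T:general}
Let $\ell\geq7$ be prime to $p\tau$. Assume (1) and (2), and assume (3) for every quadratic extension of $F$. Then among any $\tau+1$ distinct characters $\eta_0,\dots,\eta_\tau$ of $\Gal(\overline F/F)$ with values in $\{\pm1\}$ there are two, $\eta_i$ and $\eta_{i'}$, such that $\m$ transfers to the field cut out by $\eta_i\eta_{i'}$. In particular, $\m$ transfers to at least $2^N/\tau-1$ of the quadratic subextensions of any extension of $F$ with group $(\Z/2\Z)^N$.
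\end{thm}

\subsection{} The order of a finite homology group is not its only analytic invariant. The linking number of two rationally trivial cycles can be computed from the heat kernel, and its class in $\Q/\Z$ is the linking pairing of their homology classes. Unlike analytic torsion, it can be twisted by Hecke operators.

Let $\eta$ be the quadratic character of $E/F$ and let $\chi$ be a Hecke character of $F$ of finite order. In dimension $3$ we take two modular symbols $Z_1$ and $Z_2$, twisted by $\chi$ and $\chi\eta$. In dimension $6$ we take a flat $Z_E$ twisted by $\chi\circ\Nm_{E/F}$, and a compact $3$-cycle $B$ built from Hermitian forms. For matching data we prove an identity of the shape
\begin{equation} \label{intro}
\lk(tZ_E,B)=\pm\,\lk(\BC(t)Z_1,Z_2)\qquad(t\in\T_E^S);
\end{equation}
the precise statements are Propositions \ref{P:heat} and \ref{P:global}. If $\m_E$ did not occur over $E$, the left side would be $\ell$-integral for $t$ in an ideal not contained in $\m_E$. On the other hand, the right side detects $\m$ as soon as $Z_1$ and $Z_2$ both generate $H_\m$. So we need one character $\chi$ for which two twisted modular symbols are non-zero modulo $\m$. This is Theorem \ref{T:nonv}, and it is what allows us to prescribe $E$.

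Several ingredients have a history. The matching of orbits behind \eqref{intro} comes from Jacquet's relative trace formulas \cite{J1,J2}; we prove directly the integral version that we need. The passage from time $u$ to time $2u$ at the infinite place is a variant of the computation on a product in \cite[\S6]{BL}. The heat kernel formula for linking numbers is a form of de Rham's theory of the Kronecker index \cite{dR}. Linking numbers of special cycles in arithmetic hyperbolic manifolds have been studied by Christensen \cite{Chr}, as coefficients of modular forms. The use of Galois conjugation in a tower of characters is due to Washington \cite{Was}. It was applied to modular symbols by Kim and Sun \cite{KS} and, over imaginary quadratic fields, by Kwon \cite{Kwon}. Kwon's theorem concerns forms in characteristic zero and a set of residual primes of positive density. We have to treat a torsion class at a given prime, and we use a theorem of Vaserstein in place of his analytic argument.

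\section{Cycles and modular symbols}

\subsection{Conventions}
From now on $\ell\geq7$ and $k=\overline{\mathbb F}_\ell$. An element of order $\ell$ in $G(E)$ would force $E$ to contain a totally real field of degree at least $3$. Hence the isotropy groups of our orbifolds have order prime to $\ell$, and Poincar\'e--Lefschetz duality holds over $\Z_{(\ell)}$. Chains, forms and currents on $Y_L(K)$ are regarded as $G(L)$-invariant objects on $X_L\times G(\A_L)/K$. Integrals and intersection numbers are taken over the quotient, in the orbifold sense.

We let $R\subset\C$ be the localization, at a prime above $\ell$, of the ring of integers of a cyclotomic field of conductor prime to $\ell$. We fix a reduction map $R\to k$ and enlarge $R$ when needed. We also fix an embedding of $\T_F^{S_0}/\m$ in $k$, and we assume that $\rho_\m$ is irreducible.

The Borel--Serre boundary $\partial Y_L(K)$ is induced from the Borel subgroup and fibres in tori over the spaces attached to the diagonal torus. Every mod $\ell$ system of Hecke eigenvalues in its homology is therefore a sum of two ray class characters (see \cite{Harder} and \cite[\S4]{NT}). Consequently
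\begin{equation} \label{eis}
H_*(\partial Y_F(K),\Z)_\m=0,\quad\text{and under (3)}\quad H_*(\partial Y_E(K_E),\Z)_{\m_E}=0,
\end{equation}
for all levels and for any finite set of omitted Hecke operators.

\subsection{Twisted cycles}
We write $[t]=\mat t001$, $n(x)=\mat1x01$, $\bar n(x)=\mat10x1$ and $w=\mat01{-1}0$. Let $A=\{[t]\}$ be the diagonal torus. Let $\sigma\subset\mathbb H^3$ be the geodesic oriented from $0$ to $\infty$, and put $\sigma_F=\sigma$ and $\sigma_E=\sigma\times\sigma$.

Let $\mu$ be a character of $L^\times\backslash\A_L^\times$ of finite order. A function $\phi$ on $G(\A_L)/K$, with values in $R$ or $k$, is \emph{of type $\mu$} if $\phi([t]g)=\mu(t)\phi(g)$ and its support is a finite union of $A(\A_L)$-orbits. It defines a locally finite cycle
$$Z(\phi)=\sum_{\gamma\in G(L)/A(L)}\ \sum_{g\in G(\A_L)/K}\phi(\gamma^{-1}g)\ \gamma\sigma_L\times\{g\}.$$
This is a finite combination of geodesics joining cusps if $L=F$, and of flat cylinders joining cusps if $L=E$. Hecke operators satisfy $TZ(\phi)=Z(T\phi)$. We use the same terminology locally. If $\mu_v$ is unramified and $K_v$ is maximal, the \emph{basic function} is the function of type $\mu_v$ supported on $A(L_v)K_v$ and equal to $1$ at the origin.

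\subsection{Modular symbols}
A \emph{symbol} is a function $\Phi(r,s;g)\in k$ of $r,s\in\mathbb P^1(F)$ and $g\in G(\A_F)$ which is invariant under the diagonal action of $G(F)$, right invariant under an open subgroup, and such that $\Phi(r,s;g)+\Phi(s,s';g)=\Phi(r,s';g)$. The group $G(\A_F)$ acts on symbols by right translation. The symbols fixed by $K$ are the homomorphisms $H_1(Y_F(K),\partial Y_F(K);\Z)\to k$, and
\begin{equation} \label{eval}
\Phi(Z(\phi))=\sum_{g\in A(F)\backslash G(\A_F)/K}\frac{\phi(g)\,\Phi(0,\infty;g)}{|A(F)\cap gKg^{-1}|}.
\end{equation}
An \emph{eigensymbol} is a non-zero symbol on which almost all $T_v$ act by their residues modulo $\m$. By \eqref{eis} there is an eigensymbol $\Phi_0$ of level $K_0(\n)$ that factors through $H/\m H$ and takes values in a finite field $k_0$. We say that a character $\mu$ with values in $k^\times$ is \emph{good} if $\Phi_0(Z(\phi))\neq0$ for some $\phi$ of type $\mu$ and level $K_0(\n)$. If $\mu$ is good then so is $\mu^{|k_0|}$, as one sees by applying Frobenius to \eqref{eval}.

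\section{Simultaneous non-vanishing}

We keep the notation $p,\p,\mathcal G,\tau$ of the introduction, and view $\mathcal G$ as $F^\times\backslash\A_F^\times/\prod_{v\neq\p}\OO_v^\times$. In this section $\ell$ is prime to $p\tau\n$. Multiplicity one is not used.

\begin{thm} \label{T:nonv}
Let $\eta_0,\dots,\eta_\tau$ be Hecke characters of $F$ with values in $\{\pm1\}$. There are indices $i\neq i'$ and a character $\chi:\mathcal G\to k^\times$ of finite order such that $\chi\eta_i$ and $\chi\eta_{i'}$ are both good.
\end{thm}

\subsection{Vaserstein's theorem} \label{vas}
Let $\OO'$ be the ring obtained from $\OO_F$ by inverting one prime, and let $\N$ be a non-zero ideal of $\OO'$. Let $\mathcal E(\N)$ be the group generated by $n(\N)$ and $\bar n(\N)$. Let $\Gamma(\N,\N)\subset\SL_2(\OO')$ consist of the matrices $\mat abcd$ with $b,c\in\N$ and $a,d\in1+\N^2$. By Vaserstein \cite{Vas} and Liehl \cite{Liehl}, $\mathcal E(\N)$ is a normal subgroup of $\Gamma(\N,\N)$ whose index divides the number of roots of unity in $F$. This index is prime to $\ell$.

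For a symbol $\Phi$ and a fixed $g$, the map $\gamma\mapsto\Phi(r,\gamma r;g)$ is a homomorphism on any subgroup of $G(F)$ that preserves $\Phi(\cdot,\cdot;g)$, and it does not depend on $r$. Call $\Phi$ \emph{congruence} if, for every $g$, this map vanishes on some congruence subgroup of $\SL_2(F)$.

\begin{lem} \label{L:noncong}
An eigensymbol is not congruence, and it is not fixed by $n(F_v)$ for any $v$.
\end{lem}
\begin{proof}
Suppose that $\Phi$ is congruence. The map $\gamma\mapsto\gamma^2/\det\gamma$ sends small congruence subgroups of $G(F)$ into small congruence subgroups of $\SL_2(F)$. As $\ell$ is odd, $\Phi$ has zero image in $H^1(Y_F(K),k)$ for $K$ small enough. So $\Phi$ comes from $H^0(\partial Y_F(K),k)$, which contradicts \eqref{eis}.

A smooth vector fixed by $n(F_v)$ is fixed by $\SL_2(F_v)$. In that case each homomorphism $\gamma\mapsto\Phi(r,\gamma r;g)$ is defined on a group $\Gamma(\N,\N)$ over $\OO_F[1/v]$. It kills unipotent elements, so it vanishes by \S\ref{vas}. Then $\Phi$ is congruence.
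\end{proof}

Fix an additive character $\psi:F_\p=\Q_p\to k^\times$ with kernel $\OO_\p$, and an integer $j\geq2$.

\begin{lem} \label{L:twist}
Let $\eta$ be a Hecke character with values in $\{\pm1\}$. There is a finitely supported function $\phi^0:G(\A_F)/K_0(\n)\to k$, with $\phi^0([t]g)=\eta(t)\phi^0(g)$ for $t\in\prod_{v\neq\p}\OO_v^\times$, such that $\Phi=\sum_g\phi^0(g)\,g\Phi_0$ is non-zero and
\begin{equation} \label{whit}
n(u)\Phi=\psi(u)\Phi\qquad(u\in\p^{-j}).
\end{equation}
\end{lem}
\begin{proof}
We modify $\Phi_0$ one place at a time; let $\Phi$ be the eigensymbol obtained so far. At a place $v\neq\p$ where $\eta$ has conductor exponent $c>0$, we apply an operator
$$\sum_{u\in(\OO_v/\varpi^e)^\times}\eta(u)\,n(u/\varpi^e),\qquad e\geq c,$$
where $\varpi$ is a uniformizer. It has the required equivariance, and we must choose $e$ so that it does not kill $\Phi$.

Suppose that $v\nmid\ell$, and let $\psi_v$ be an additive character of conductor $\OO_v$. By Lemma \ref{L:noncong} there is a non-zero $a\in\OO_v$ such that $\psi_v(a\,\cdot)$ occurs in $\Phi$ under $n(\varpi^{-e}\OO_v)$, with $e=v(a)+c$. On this component our operator acts by a power of $q_v$ times a primitive Gauss sum, which is non-zero in $k$.

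Suppose that $v\mid\ell$. Then $c=1$ and $\Phi$ is fixed by $K_v=G(\OO_v)$. Take $e=1$. After translation by $[\varpi]$, our operator becomes a non-zero element of degree $0$ in the permutation module on the neighbours of the vertex $K_v$ of the tree. The elements of degree $0$ form the Steinberg module, which is irreducible in its defining characteristic. So if the operator kills $\Phi$, then $g\Phi$ is the same for all neighbours $gK_v$. This vector is fixed by the stabilizers of two adjacent vertices, hence by $\SL_2(F_v)$, against Lemma \ref{L:noncong}.

At $\p$, Lemma \ref{L:noncong} gives $a\neq0$ such that $\psi(a\,\cdot)$ occurs in $\Phi$ under $n(a^{-1}\p^{-j})$. We project onto this component and translate by $[a]$.
\end{proof}

Let $\pi\in\OO_F$ generate a positive power of $\p$. Given an eigensymbol $\Phi$ satisfying \eqref{whit}, call $y\in F_\p^\times$ \emph{bad} if $\Phi(0,\infty;[t]n(y))=0$ for all $t\in\A_F^\times$. Call $m>0$ \emph{bad} if all the elements of $\pi^{-m}(1+\p^j)$ are bad.

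\begin{prop} \label{P:nowhere}
Every arithmetic progression has a subprogression containing only finitely many bad integers.
\end{prop}
\begin{proof}
Suppose that every subprogression of $m_1+M\Z$ contains infinitely many bad integers. We show that $\Phi$ is congruence.

Fix an idele $t_0$ with trivial component at $\p$. For $g\in\GL_2(F_\p)$ put
$$S_g(r,s)=\Phi(r,s;[t_0]g),\qquad P(g)=S_g(0,\infty).$$
These are right invariant under the principal congruence subgroup of some level $\p^J$. There is a non-zero ideal $\N$ of $\OO'=\OO_F[1/\pi]$ such that $S_{\mu g}(\mu r,\mu s)=S_g(r,s)$ for all $\mu\in\GL_2(\OO')$ with $\mu\equiv1$ mod $\N$. For $g=\mat abcd$ with $ac\neq0$, define
$$\kappa(g)=\frac{\det g}{ac},\qquad P^+(g)=P(n(-a/c)g),\qquad P^-(g)=P(\bar n(-c/a)g).$$
Finally let $\mathcal C=-\pi^{-m_1+M\Z}(1+\p^j)$, a coset of a subgroup of finite index in $F_\p^\times$.

\smallskip
\noindent{\it Step 1. If $\kappa(g)\in\mathcal C$, then}
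\begin{equation} \label{three}
P(g)=P^+(g)+P^-(g).
\end{equation}
Choose $\alpha\in\N$ very close to $a/c$ in $F_\p$. Let $u=\pi^m$, where $m$ is a large multiple of $M$ and of the order of $\pi$ modulo $\alpha\N$. Then $\beta=(1-u)/\alpha$ belongs to $\N$ and is very close to $c/a$. The matrix $\mu=\mat1\alpha\beta1$ has determinant $u$, so it lies in $\GL_2(\OO')$, and $\mu\equiv1$ mod $\N$. Going from $0$ to $\infty$ through $1/\beta=\mu\infty$ and $\alpha=\mu0$, we get
$$P(g)=P(\bar n(-\beta)g)-P(\mu^{-1}g)+P(n(-\alpha)g).$$
As $P$ is locally constant, the outer terms are $P^-(g)$ and $P^+(g)$. Up to a scalar, $\mu^{-1}g$ is the matrix
$$\mat{a'}{b'}{c'}{d'}=\mat{a-\alpha c}{b-\alpha d}{c-\beta a}{d-\beta b}=d'\,[t]\,n(y)\,\bar n(c'/d'),\qquad y=\frac{b'd'}{u\det g},$$
for some $t\in F_\p^\times$. Here $c'$ is close to $0$, $d'$ is close to $\det g/a$ and $b'$ is close to $-\det g/c$. Hence $c'/d'\in\p^J$ and $y\in-\kappa(g)\pi^{-m}(1+\p^j)$. By our assumption, $m$ can be chosen so that $y$ is bad. Then $P(\mu^{-1}g)=0$, which proves \eqref{three}.

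\smallskip
\noindent{\it Step 2. If $|y|$ is large enough, then $P([t]n(y))=0$ for all $t\in F_\p^\times$.}
Put $x=ty$ and $Q(x,t)=P([t]n(y))=P(n(x)[t])$. Then $Q(x+tu,t)=\psi(u)Q(x,t)$ for $u\in\p^{-j}$, and $Q$ is unchanged when $t$ is multiplied by an element of $1+\p^J$. The matrix $g=n(x)[t]\bar n(s/y)$ has $\kappa(g)=y/(s(1+s))$. If this lies in $\mathcal C$ and $s/y\in\p^J$, then \eqref{three} reads
\begin{equation} \label{three2}
Q(x,t)=Q(-x/s,\,t)+Q(x(1+s),\,t(1+s)^2).
\end{equation}
We can choose $s_0$, in a fixed finite subset of $\p^j-\{0\}$, with $y/s_0\in\mathcal C$. For $|y|$ large, \eqref{three2} then holds for all $s$ in the disc $D=s_0+y^{-1}\p^{-1}$. On $D$ the last term is a constant multiple of $\psi(y(s-s_0)/(1+s_0)^2)$.

Given $s\in D$ and $u\in\p^{-1}$, define $s'$ by $1/s'=1/s-u/y$. Then $s'-s\in y^{-1}\OO_\p$. So replacing $s$ by $s'$ leaves the last term of \eqref{three2} unchanged, while it multiplies $Q(-x/s,t)$ by $\psi(u)$. It follows that $Q(-x/s,t)=0$ on $D$. Now \eqref{three2} equates the constant $Q(x,t)$ with a multiple of a non-trivial character of $s-s_0$. Hence $Q(x,t)=0$.

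\smallskip
\noindent{\it Step 3.}
By Step 2, the argument of Step 1 proves \eqref{three} for all $g$ with $ac\neq0$. Fix $g$ with $g\infty\notin\mathbb P^1(F)$. For $\gamma\in\mathcal E(\N)$ we have $P(\gamma^{-1}g)=S_g(\gamma0,\gamma\infty)$, so that
$$S_g(\gamma\infty,\infty)+P^+(\gamma^{-1}g)=S_g(\gamma0,\infty)-P^-(\gamma^{-1}g).$$
The left side is unchanged when $\gamma$ is multiplied on the right by $n(\N)$, and the right side is unchanged under $\bar n(\N)$. So both are independent of $\gamma$. Since $P^+$ is locally constant, $S_g(\gamma\infty,\infty)=0$ for all $\gamma\in\mathcal E(\N)$ close enough to $1$ at $\p$. By \S\ref{vas}, the homomorphism $\gamma\mapsto S_g(\infty,\gamma\infty)$ vanishes on a congruence subgroup of $\SL_2(F)$.

The $g$ we have used are dense in $\GL_2(F_\p)$. By strong approximation, the elements $[t_0]g$ represent all the classes in $G(F)\backslash G(\A_F)/K$, for any level $K$. So $\Phi$ is congruence, which contradicts Lemma \ref{L:noncong}.
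\end{proof}

\subsection{Proof of Theorem \ref{T:nonv}}
Write $\mathcal G=\Z_p\times\mathcal G_{\rm tors}$, and enlarge $k_0$ so that it contains the values of all characters of $\mathcal G_{\rm tors}$. Choose $j\geq2$ such that $1+p^j\Z_p$ lies in the closure of the group generated by $|k_0|$ in $\Z_p^\times$. Let $\phi_i^0$ and $\Phi_i$ be attached to $\eta_i$ by Lemma \ref{L:twist}. Applying Proposition \ref{P:nowhere} to each $\Phi_i$ in turn, we find arbitrarily large $m$ that are bad for none of them. So there are $y_i\in\pi^{-m}(1+\p^j)$ such that the functions
$$f_i(t)=\eta_i(t)\,\Phi_i(0,\infty;[t]n(y_i))$$
are all non-zero. They are locally constant functions on $\mathcal G$.

Let $U=1+\pi^m\p^{-j}$. For $m$ large, $U$ embeds as an open subgroup of the factor $\Z_p$ of $\mathcal G$. By \eqref{whit} and the identity $[t']n(y)=n(y)n((t'-1)y)[t']$, every $f_i$ transforms under $U$ by the same character $t'\mapsto\psi((t'-1)\pi^{-m})$, which has order $p^j$.

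The finite quotients of $\mathcal G$ have order prime to $\ell$. So there are characters $\chi_i$ of $\mathcal G$ with $\sum_t\chi_i(t)f_i(t)\neq0$, the sum being over a large finite quotient. The $\chi_i$ have a common restriction to $U$, of order $p^j$. By \eqref{eval}, this sum is a non-zero multiple of $\Phi_0(Z(\phi))$, where
$$\phi(g)=\sum_{t\in\A_F^\times/V}\chi_i\eta_i(t)\,\phi_i^0(n(-y_i)[t]^{-1}g)$$
and $V$ is the product of $\prod_{v\neq\p}\OO_v^\times$ with a small open subgroup of $\OO_\p^\times$. Thus $\chi_i\eta_i$ is good.

Two of the characters, say $\chi_i$ and $\chi_{i'}$, agree on $\mathcal G_{\rm tors}$. On $\Z_p$, one is the $e$-th power of the other with $e\equiv1$ mod $p^j$. Therefore $\chi_{i'}=\chi_i^{|k_0|^N}$ for some $N$. Then $\chi_{i'}\eta_i=(\chi_i\eta_i)^{|k_0|^N}$ is good, and we take $\chi=\chi_{i'}$. \qed

\section{Linking numbers and heat kernels}

In this section $Y'=Y_L(K)$, with $L=F$ or $E$. We write $\delta_C$ for a current $C$ regarded as a generalized form. The signs $\pm$ depend only on dimensions.

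\subsection{Tame currents}
Let $\dep(x)$ be the distance from $x\in Y'$ to a fixed compact set. Each cusp of $Y'$ is the product of a compact cross-section and a half-line $[y_0,\infty)$; the half-line scales all the height coordinates of $X_L$ by the same factor. Let $\Av$ denote averaging along the unipotent radical of the cusp.

Let $\Sigma$ be a set of cusps. A complex current is \emph{$\Sigma$-tame} if it is the sum of a compactly supported current and of finitely many products $c\times[y,\infty)$ lying in cusps of $\Sigma$, where $c$ is a current on the cross-section with $\Av(c)=0$. A cycle is \emph{$\Sigma$-null} if it is the boundary of a $\Sigma$-tame current. Deep in the cusps, Hecke correspondences are given by elements of a Borel subgroup. They therefore preserve these two properties, provided that they preserve $\Sigma$.

\begin{lem} \label{L:null}
Let $Z=Z(\phi)$ enter only cusps in a Hecke-stable set $\Sigma$, and let $t$ be a Hecke operator that kills $H_*(\partial Y',\C)$. Then $tZ=Z_c+\partial C$, with $Z_c$ closed and compactly supported and $C$ a $\Sigma$-tame current. If moreover $t'$ kills the class of $Z_c$ in $H_*(Y',\C)$, then $t'tZ$ is $\Sigma$-null.
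\end{lem}
\begin{proof}
In a cusp, $tZ$ is a product $c\times[y,\infty)$, and $c=\partial c_1$ in the cross-section by our assumption on $t$. If $L=F$, then $c$ is a $0$-cycle. If $L=E$, the cross-section fibres in tori over a circle, and $c$ is a combination of closed curves whose unipotent coordinate is constant in the universal cover. In both cases $\Av(c)$ is a fixed current multiplied by the degree of $c$ (over the base circle if $L=E$). This degree is zero because $c$ bounds. So $c=\partial c_2$ with $c_2=c_1-\Av(c_1)$, and we take for $C$ the sum of the currents $\pm c_2\times[y,\infty)$. The last assertion follows.
\end{proof}

\subsection{} We use the standard Gaussian bounds for the heat kernel on forms on $X_L$. For $u$ in a bounded interval, each derivative of the kernel of $e^{-u\Delta}$ is $O(u^{-N}e^{-d(x,x')^2/5u})$ for some $N$. The lift of a tame current to $X_L$ grows at most exponentially with the depth, so the heat operator can be applied to it.

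\begin{lem} \label{L:decay}
If $C$ is tame, then $\omega=e^{-\Delta}\delta_C$ and its derivatives decay faster than any exponential function of the depth.
\end{lem}
\begin{proof}
The Gaussian bounds give $|\nabla^i\omega|\ll_ie^{c\,\dep}$, with $c$ independent of $i$. In a cusp, $\omega$ is periodic under a unipotent lattice whose fundamental domain has diameter $O(e^{-c'\dep})$. Integrating by parts $i$ times along the unipotent radical gives $|\omega-\Av\,\omega|\ll_ie^{(c-ic')\dep}$.

The operator $\Av$ commutes with the heat operator, and it kills the part of the lift of $C$ that lies in a deep horoball. So $\Av\,\omega$ comes from the part of the lift outside the horoball, and it has Gaussian decay. The same argument applies to the derivatives.
\end{proof}

\subsection{} Let $\Sigma_a$ and $\Sigma_b$ be disjoint sets of cusps, possibly empty. Let $a=\partial C_a$ and $b=\partial C_b$ be cycles with disjoint supports, where $C_a$ is $\Sigma_a$-tame, $C_b$ is $\Sigma_b$-tame and $\dim a+\dim b=\dim Y'-1$. The supports of $C_a$ and $C_b$ meet in a compact set, and the \emph{linking number} is the intersection number
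$$\lk(a,b)=C_a\cdot b=\pm\,C_b\cdot a .$$
It is unchanged if $C_a$ is replaced by any current with boundary $a$ that enters only cusps of $\Sigma_a$. The same holds for $C_b$. We also put
$$J_u(a,b)=\int_bd^*e^{-u\Delta}\delta_a .$$

This integral makes sense whenever $a$ and $b$ are cycles of the kinds we consider that enter no common cusp. Indeed, points $x$ and $x'$ of their supports satisfy $d(x,x')\geq\dep(x)+\dep(x')-O(1)$. The integral thus converges absolutely, even after the heat kernel of $Y'$ is written as a sum of kernels on $X_L$. The same is true with $C_a$ and $C_b$ in place of $a$ and $b$. This justifies the uses of Fubini's and Stokes' theorems below. Hecke operators are self-adjoint for $J_u$, since the centre of $G$ is trivial.

\begin{prop} \label{P:heat}
We have $\int_0^\infty J_u(a,b)\,du=\pm\,\lk(a,b)$.
\end{prop}
\begin{proof}
Let $I(u)=\int_be^{-u\Delta}\delta_{C_a}$. Since $b$ is closed, $I'(u)=\pm J_u(a,b)$. So it is enough to compute the limits of $I$ at $\infty$ and at $0$.

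The forms $\omega_a=e^{-\Delta}\delta_{C_a}$ and $\omega_b=e^{-\Delta}\delta_{C_b}$ are square integrable by Lemma \ref{L:decay}, and
$$I(u+2)=\pm\int_{Y'}\omega_b\wedge d\,e^{-u\Delta}\omega_a .$$
The operator $d\,e^{-u\Delta}$ has $L^2$-norm $O(u^{-1/2})$. Hence $I(u)\to0$ as $u\to\infty$.

The current $\delta_{C_a}$ is closed near $b$, and its support meets $b$ in a compact set. De Rham's regularization \cite{dR} gives $\delta_{C_a}=\theta+d\nu$, where $\nu$ has compact support and $\theta$ is smooth near $b$ and vanishes near the ends of $b$. Moreover $\int_b\theta=\pm C_a\cdot b$. By Stokes' theorem $I(u)=\int_be^{-u\Delta}\theta$, and by the Gaussian bounds this tends to $\int_b\theta$ as $u\to0$.
\end{proof}

\section{Local computations}

We fix a finite place $v$ of $F$ and drop it from the notation. So $F$ is a local field, with integers $\OO$, uniformizer $\varpi$ and residue field of order $q$, and $E$ is a quadratic \'etale algebra with character $\eta$ and norm $\Nm$. Let $\chi:F^\times\to R^\times$ be a character of finite order prime to $\ell$.

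\subsection{Orbital sums}
Let $\HH$ be the set of invertible Hermitian matrices $h=\mat\alpha\beta{\bar\beta}\delta$, with $\GL_2(E)$ acting by $g\cdot h=gh\,{}^t\bar g$. On $\GL_2(F)$ and on $\HH$ we have the invariants
$$\xi\mat\alpha\beta\gamma\delta=\frac{\alpha\delta}{\beta\gamma},\qquad x=\frac1{1-\xi}=\frac{\beta\gamma}{\beta\gamma-\alpha\delta}.$$
Modulo scalars, the matrices with non-zero entries and given $\xi\neq0,1$ form one free orbit: under $A(F)\times A(F)$ in the first case, and under $A(E)$ in the second. Both orbits contain $h_\xi=\mat\xi111$.

For $R$-valued functions $\phi_1,\phi_2$ on $G(F)/K$, of types $\chi$ and $\chi\eta$, put
$$O(\xi)=\sum_{g\in G(F)/K}\phi_1(g)\,\phi_2(wh_\xi^{-1}g).$$
Now let $\phi_E$ be a function of type $\chi\circ\Nm$ on $G(E)/K_E$. Let $f:\HH\to R$ be locally constant, compactly supported modulo scalars and $K_E$-invariant, with $f(\lambda h)=\eta(\lambda)f(h)$ for $\lambda\in F^\times$. (The centre of $\GL_2(E)$ acts by norms, so $G(E)$ acts on such functions.) Put
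$$O_E(\xi)=\sum_{g\in G(E)/K_E}\phi_E(g)\,f(g^{-1}\cdot h_\xi).$$
We say that $(\phi_E,f)$ \emph{matches} $(\phi_1,\phi_2)$ if $O_E=O$. In both sums, Hecke operators can be moved from one function to the other.

\subsection{Split places} \label{split}
If $E=F\times F$, then $\HH=\GL_2(F)$ with the action $g_1h\,{}^tg_2$. Take $K_E=K\times K$ and $\phi_E=\phi_1\otimes\phi_2$, and let $f$ be the characteristic function of $Kw$ modulo scalars. In $G$ we have ${}^tg^{-1}=wgw$. So $f((g_1,g_2)^{-1}\cdot h)\neq0$ exactly when $g_2K=wh^{-1}g_1K$, and the two sums agree term by term. If $K$ is maximal, the two Hecke operators of $E$ both correspond to $T_v$.

\subsection{Inert places}
Suppose that $E/F$ is an unramified field extension, that $q$ is odd and that $\chi$ is unramified. Take $K$ and $K_E$ maximal, and let $\phi_1,\phi_2,\phi_E$ be the basic functions. Let $T(i)$ be the Hecke operator given by the integral matrices whose determinant has valuation $i$. Let $f_i(h)$ be $\eta(\lambda)$ if $\lambda h$ is integral with determinant of valuation $i$ for some $\lambda\in F^\times$, and $0$ otherwise.

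\begin{prop} \label{P:inert}
The pair $(\phi_E,f_i)$ matches $(\phi_1,T(i)\phi_2)$. For every Hecke operator $t$ of $G(E)$, the pair $(t\phi_E,f_0)$ matches $(\BC(t)\phi_1,\phi_2)$.
\end{prop}
\begin{proof}
The sum $O(\xi)$ runs over the valuations of the entries of the integral matrices $\mat\alpha\beta\gamma\delta$ with invariant $\xi$ and determinant of valuation $i$. Each term has weight $\chi(\delta^2/\beta\gamma)\eta(\delta/\gamma)$. The conditions on the valuations are
$$v(\beta\gamma)=i+v(x),\qquad v(\alpha\delta)=i+v(\xi x).$$
The sum of $\eta(\gamma)$ over $0\leq v(\gamma)\leq i+v(x)$ is $1$ if $i+v(x)$ is even and non-negative, and $0$ otherwise. This is the number of classes $\beta\in E^\times/\OO_E^\times$ that are integral with $v(\Nm\beta)=i+v(x)$. The sum $O_E(\xi)$ runs over these $\beta$ and the same $\delta$, with weight $\chi(\delta^2/\Nm\beta)\eta(\delta)$. This proves the first assertion.

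Let $e_d$ be defined like $f_{2d}$, but with $\lambda h$ primitive. Then $e_0=f_0$ and $e_d=f_{2d}+f_{2d-2}$ for $d\geq1$. Consider the $q^2+1$ sublattices of index $q^2$ in the Hermitian lattice $\mathrm{diag}(1,\varpi^{2d})$. If $d=0$, then $q+1$ of them have Gram matrix $\varpi$ times a unimodular one, and $q^2-q$ have Gram matrix equivalent to $\mathrm{diag}(1,\varpi^2)$. If $d\geq1$, one gives $\varpi^2\mathrm{diag}(1,\varpi^{2d-2})$ and $q^2$ give $\mathrm{diag}(1,\varpi^{2d+2})$. So the standard Hecke operator $T'$ of $G(E)$ satisfies
$$T'e_0=e_1-(q+1)e_0,\quad T'e_1=e_2+(q^2-q)e_0,\quad T'e_d=e_{d+1}+q^2e_{d-1}\ \ (d\geq2).$$
Equivalently, $T'f_0=f_2-qf_0$ and $T'f_{2d}=f_{2d+2}+q^2f_{2d-2}$ for $d\geq1$. Multiplication by $T_v^2-2q$ acts on the $T(2d)$ by the same formulas. The second assertion therefore follows from the first.
\end{proof}

\subsection{} At the remaining places we only need the existence of matching functions, but they must take their values in $R$.

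\begin{prop} \label{P:transfer}
Let $E$ be a field. Every pair $(\phi_1,\phi_2)$ is matched by an $R$-valued pair $(\phi_E,f)$. Finitely many pairs can be matched using the same $K_E$ and $\phi_E$.
\end{prop}
\begin{proof}
It is enough to find an $R$-valued $f$ such that $f([s]\cdot h)=\chi(\Nm s)f(h)$ for $s\in\OO_E^\times$, and
\begin{equation} \label{goal}
O(\xi)=\sum_{s\in E^\times/\OO_E^\times}\chi(\Nm s)\,f([s]^{-1}\cdot h_\xi).
\end{equation}
Indeed, let $U$ be the kernel of $\chi\circ\Nm$ on $\OO_E^\times$; its index is prime to $\ell$. Let $K_E$ be the product of $[U]$ with a small principal congruence subgroup. Then the function $\phi_E$ supported on $A(E)K_E$ and equal to $[\OO_E^\times:U]^{-1}$ at the origin gives $O_E=O$.

The group $[\varpi]^\Z$ acts freely on $A(\OO)\backslash G(F)/K$. Let $\phi_i^0$ be the restriction of $\phi_i$ to a fundamental domain for this action, and put $\varphi(h)=\sum_g\phi_1^0(g)\phi_2^0(wh^{-1}g)$. The function $\varphi$ on $G(F)$ is $R$-valued, locally constant and compactly supported, and
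$$O(\xi)=\sum_{t,t'\in F^\times/\OO^\times}\chi(t)\,\chi\eta(t')\,\varphi([t]^{-1}h_\xi[t']^{-1}).$$
We cut $\varphi$ into two parts according to the size of $\xi$.

\smallskip
\noindent{\it Large $\xi$.} Put $\varphi^\sharp(\beta,\gamma)=\sum_{t\in F^\times/\OO^\times}\chi(t)\varphi\big([t]^{-1}\mat1\beta\gamma1\big)$. On the part where $|\xi|>1$, this is a locally constant and compactly supported function of $(\beta,\gamma)$, and
$$O(\xi)=\chi(\xi)\sum_{\lambda\in F^\times/\OO^\times}\eta(\lambda)\,\varphi^\sharp(\lambda/\xi,1/\lambda).$$
For $|\xi|$ large, the terms near each of the two coordinate axes add up to a constant and to a constant times $\eta(\xi)$. The terms near the origin vanish if $\eta$ is ramified, and otherwise form an alternating sum that depends only on the parity of $v(\xi)$. So there is $M>1$ such that $O(\xi)/\chi(\xi)$ depends only on $\eta(\xi)$ for $|\xi|\geq M$.

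Given $\alpha_0\in F^\times$, consider the function $f$ supported on the scalar multiples of the matrices $\mat\alpha\beta{\bar\beta}1$ with $\alpha\in\alpha_0\Nm(\OO_E^\times)$ and $|\Nm\beta/\alpha|\leq1/M$, and equal to $\chi(\alpha)$ on these matrices. For this $f$, the right side of \eqref{goal} is $\chi(\xi)$ if $|\xi|\geq M$ and $\eta(\xi)=\eta(\alpha_0)$, and $0$ otherwise. An $R$-linear combination of two such functions accounts for $O$ on $|\xi|\geq M$.

\smallskip
\noindent{\it Bounded $\xi$.} Restrict $\varphi$ to $|\xi|<M$, and put $\varphi^\flat(\alpha,\delta)=\sum_{t\in F^\times/\OO^\times}\chi(t)\varphi\big([t]^{-1}\mat\alpha11\delta\big)$. This is locally constant and compactly supported in $\{\alpha\delta\neq1\}$. It satisfies $\varphi^\flat(u\alpha,\delta/u)=\chi^2\eta(u)\varphi^\flat(\alpha,\delta)$ for $u\in\OO^\times$, and for $|\xi|<M$ we have
$$O(\xi)=\sum_{\lambda\in F^\times/\OO^\times}\chi^2\eta(\lambda)\,\varphi^\flat(\xi/\lambda,\lambda).$$
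Define $f$ on the open subset of $\HH$ where $\beta\in F^\times\OO_E^\times$ by
$$f\big(\lambda\,[s]\cdot\mat\alpha11\delta\big)=\eta(\lambda)\chi(\Nm s)\,\varphi^\flat(\alpha,\delta)\qquad(\lambda\in F^\times,\ s\in\OO_E^\times),$$
and extend it by zero. The transformation law of $\varphi^\flat$ shows that $f$ is well defined. In \eqref{goal} only the classes $s=\lambda\in F^\times/\OO^\times$ contribute, and $[\lambda]^{-1}\cdot h_\xi=\lambda^{-1}\mat{\xi/\lambda}11\lambda$. So this $f$ accounts for $O$ on $|\xi|<M$.
\end{proof}

\section{Comparison of linking numbers}

We return to the global setting. Let $\eta$ be the character of $E/F$, and let $\chi$ be an $R$-valued Hecke character of $F$ of finite order prime to $\ell$.

\subsection{Two auxiliary primes} \label{aux}
Choose a prime $v_0$ inert in $E$. Choose a prime $v_1$ split in $E$, different from its complex conjugate $\bar v_1$, and such that $\chi_{v_1}=1$. We require $v_0,v_1,\bar v_1$ to be distinct, prime to $2\ell\n$, and unramified for $\chi$ and $\eta$. The first prime will make $B$ compact, and the second will keep the cycles apart.

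Let $Y'=Y_F(K_0(\n v_1))$. At $v_1$, functions of level $K_0(\n)$ live on the vertices of the tree and functions of level $K_0(\n v_1)$ live on the oriented edges. Let $o$ and $e$ send an edge to its origin and its extremity. With $T=T_{v_1}$, put
$$\iota^+=o^*(T-1)-e^*,\qquad\iota^-=e^*(T-1)-o^*.$$
These operators also map the homology of $Y$ to that of $Y'$. We have $o_*o^*=e_*e^*=q_{v_1}+1$ and $o_*e^*=e_*o^*=T$. So the composite of $\iota^+$ with the adjoint of $\iota^-$ is
\begin{equation} \label{W}
W(T)=T(T-1)^2-2(q_{v_1}+1)(T-1)+T .
\end{equation}
If $q_{v_1}\equiv1$ mod $\ell$, then $W(T)\equiv(T-2)(T^2-2)$.

The basic function at $v_1$ is the characteristic function of the standard apartment. The operator $T-1$ sends it to that of the vertices at distance at most $1$ from the apartment. Its image $\phi^+$ under $\iota^+$ is therefore the characteristic function of the edges that leave such a vertex and point \emph{away} from the apartment. Its image $\phi^-$ under $\iota^-$ is the characteristic function of the opposite edges.

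A cusp of $Y'$ is represented by a pair $(r,g)$ with $r\in\mathbb P^1(F)$. We put it in $\Sigma^+$ or $\Sigma^-$ according as the edge defined by $g_{v_1}$ points away from or towards the end $r$. These two sets are stable under the Hecke operators at the other primes.

\subsection{Admissible pairs} \label{adm}
Let $\phi_1=\otimes\phi_{1,v}$ and $\phi_2=\otimes\phi_{2,v}$ be $R$-valued functions of level $K_0(\n v_1)$ and types $\chi$ and $\chi\eta$. We call the pair \emph{admissible} if its components are $(\phi^+,\phi^-)$ at $v_1$, basic at $\bar v_1$, and $(\text{basic},\,T_{v_0}\text{basic})$ at $v_0$. Then $Z(\phi_1)$ enters only cusps of $\Sigma^+$, and $Z(\phi_2)$ only cusps of $\Sigma^-$.

Let $S$ be a finite set containing $v_0,v_1,\bar v_1$, the primes dividing $2\ell\n$, those where $\chi$ or $\eta$ ramifies, and those where the pair is not basic. We choose matching local pairs $(\phi_{E,v},f_v)$ as follows. We use \S\ref{split} at the split places. We use Proposition \ref{P:inert} at $v_0$ (with $f_1$), at $\bar v_1$ if it is inert, and at the inert places outside $S$ (with $f_0$). Elsewhere we use Proposition \ref{P:transfer}. Their products give a level $K_E$, maximal outside $S$, and functions $\phi_E$ and $f$.

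The two embeddings of $E$ that extend $F\subset\C$ identify $\HH(\C)$ with $\GL_2(\C)$. For $h\in\HH(F)$ let
$$D_h=\{(hw\cdot z,z):z\in\mathbb H^3\}\subset X_E,$$
oriented by $z$. Then $gD_h=D_{g\cdot h}$ for $g\in G(E)$. Since $\eta$ is trivial on $F^\times$, we can define an $R$-cycle of dimension $3$ on $Y_E(K_E)$ by
$$B=\sum_{h\in\HH(F)/F^\times}\ \sum_{g\in G(\A_E)/K_E}f(g^{-1}\cdot h)\ D_h\times\{g\}.$$

The cycle $B$ is compact. Indeed, the $G(E)$-orbit of $h$ is determined by $\det h$ modulo norms, so finitely many orbits contribute. For each $h$, the $g$ that contribute form a compact set modulo the adelic points of the stabilizer $\mathrm{PGU}(h)$. This group is anisotropic, because $v_0(\det h)$ is odd.

\begin{prop} \label{P:global}
Let $(\phi_1,\phi_2)$ be admissible. All the translates of $Z(\phi_1)$ and $Z(\phi_2)$ by $\T_F^S$ are disjoint, and so are the translates of $Z(\phi_E)$ and $B$ by $\T_E^S$. For $t\in\T_E^S$ and $u>0$,
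$$J_u\big(tZ(\phi_E),B\big)=\pm\,2\,J_{2u}\big(\BC(t)Z(\phi_1),Z(\phi_2)\big),$$
with a sign that is independent of all the data.
\end{prop}
\begin{proof}
Up to $G(F)$, a component of $Z(\phi_1)$ and a component of $Z(\phi_2)$ over the same $g$ are $\sigma$ and $hw\sigma$, where $h\in G(F)$ and $\phi_1(g)\phi_2(wh^{-1}g)\neq0$. Let $x$ be the invariant of $h$. At $v_1$ there is an edge that points away from the standard apartment and towards its translate by $h$. These two apartments are thus disjoint, which means that $v_1(x)<0$. At $\bar v_1$ the two apartments meet, so $\bar v_1(x)\geq0$. Hence $x\notin\Q$. In particular the entries of $h$ are non-zero, and $\xi$ is not real. The ratio of the endpoints of $hw\sigma$ is $\xi^{\pm1}$, so this geodesic neither meets $\sigma$ nor shares an endpoint with it.

Up to $G(E)$, a component of $Z(\phi_E)$ and a component of $B$ are $\sigma\times\sigma$ and $D_h$. By our choice of local functions, $x(h)$ satisfies the same conditions at $v_1$ and $\bar v_1$. Moreover $D_{h_\xi}$ meets $\sigma\times\sigma$ only if $h_\xi w\sigma$ meets $\sigma$. Hecke operators outside $S$ do not affect these arguments. This proves the disjointness, and shows that only the free orbits of the matrices $h_\xi$ contribute.

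For geodesics in $\mathbb H^3$ write $j_u(\sigma_1,\sigma_2)=\int_{\sigma_2}d^*e^{-u\Delta}\delta_{\sigma_1}$. Unfolding gives
\begin{align*}
J_u\big(\BC(t)Z(\phi_1),Z(\phi_2)\big)&=\sum_{\xi\in F-\{0,1\}}j_u(\sigma,h_\xi w\sigma)\prod_vO_v(\xi),\\
J_u\big(tZ(\phi_E),B\big)&=\sum_{\xi\in F-\{0,1\}}\Big(\int_{D_{h_\xi}}d^*e^{-u\Delta}\delta_{\sigma\times\sigma}\Big)\prod_vO_{E,v}(\xi).
\end{align*}
It is enough to treat a monomial $t$, which we include in the local sums. These then agree at every $v$, by Section 5.

It remains to compare the archimedean factors. Put $\sigma'=(h_\xi w)^{-1}\sigma$, and consider the $2$-forms $\omega_1=e^{-u\Delta}\delta_{\sigma'}$ and $\omega_2=e^{-u\Delta}\delta_\sigma$ on $\mathbb H^3$. They have Gaussian decay away from two geodesics with no common endpoint. The heat kernel of $X_E$ is the product of those of its factors, so
$$\int_{D_{h_\xi}}d^*e^{-u\Delta}\delta_{\sigma\times\sigma}=\pm\int_{\mathbb H^3}\big(d^*\omega_1\wedge\omega_2+\omega_1\wedge d^*\omega_2\big).$$
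The two terms have the same integral. Indeed $\int\omega_1\wedge d^*\omega_2=\pm\int{*\omega_1}\wedge d{*\omega_2}$, which is symmetric by Stokes' theorem. By the semigroup property, their sum is $\pm2j_{2u}(\sigma',\sigma)=\pm2j_{2u}(\sigma,h_\xi w\sigma)$.
\end{proof}

\section{Application to torsion in homology}

\begin{prop} \label{P:final}
Let $\ell\geq7$, and assume the hypotheses (2) and (3) of \S\ref{hyp}. Suppose that there is a Hecke character $\chi$ of finite order, with values in $k^\times$, such that $\chi$ and $\chi\eta$ are both good. Then $\m$ transfers to $E$.
\end{prop}
\begin{proof}
We lift $\chi$ to an $R$-valued character of the same order, which is prime to $\ell$.

\smallskip
\noindent{\it Generators.} Let $\M$ be the maximal ideal of $\T_F^{S_0}\otimes R$ given by the eigenvalues of $\Phi_0$, and let $V=H_1(Y,R)_\M$. By \eqref{eis} we also have $V=H_1(Y,\partial Y;R)_\M$. By (2), $V$ is finite, and free of rank one over $(\mathbf T_\m\otimes R)_\M$. The latter ring contains $\mathbf T_\m$. Hecke operators are self-adjoint for the linking pairing, so by duality this pairing restricts to a perfect pairing
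$$\langle\ ,\ \rangle:V\times V\to\mathrm{Frac}(R)/R .$$

As $\chi$ and $\chi\eta$ are good, there are functions $\phi_1$ and $\phi_2$ of these types on whose cycles $\Phi_0$ does not vanish. We may take each of them to be supported on one orbit, and we may then lift them to $R$-valued pure tensors. Their cycles generate $V$, by Nakayama's lemma. Choose $\varepsilon\in\T_F^{S_0}\otimes R$ outside $\M$ that maps $H_1(Y,\partial Y;R)$ into its $\M$-power torsion. The classes of $\varepsilon Z(\phi_1)$ and $\varepsilon Z(\phi_2)$ are then the images of two generators $z_1,z_2$ of $V\subset H_1(Y,R)$. Choose also a finite set $\Theta\subset\T_F^{S_0}\otimes R$ that maps onto $(\mathbf T_\m\otimes R)_\M$.

\smallskip
\noindent{\it Auxiliary primes.} We choose $v_0,v_1,\bar v_1$ outside the finite set of primes involved so far. If the trace of $\rho_\m$ vanished outside $\Gal(\overline F/E)$, then $\rho_\m\simeq\rho_\m\otimes\eta$ would be reducible over $E$. So Chebotarev's theorem gives an inert prime $v_0$ with $T_{v_0}\notin\m$.

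Let $F'$ be the abelian extension of $F$ generated by $E$, the $\ell$-th roots of unity and the field cut out by $\chi$. The group $\rho_\m(\Gal(\overline F/F'))$ lies in $\SL_2(k)$, and it contains an element of trace different from $2$. Otherwise it would be a unipotent normal subgroup of an irreducible group, hence trivial, and $\rho_\m$ would have abelian image. If the trace of this element has square $2$, we replace the element by its fourth power, which is $-1$. So there is a prime $v_1$ of degree one, split completely in $F'$, with $(T_{v_1}-2)(T_{v_1}^2-2)\notin\m$. These primes are as in \S\ref{aux}, and $W(T_{v_1})\notin\m$.

\smallskip
\noindent{\it Linking in dimension $3$.} By \eqref{eis} there is a Hecke operator $t_0\notin\m$, not involving $v_0,v_1,\bar v_1$, that kills $H_*(\partial Y',R)$. For $\theta\in\Theta$ put
$$Z_1^\theta=t_0^2\,Z(\iota^+\theta\varepsilon\phi_1),\qquad Z_2=t_0^2\,Z(\iota^-T_{v_0}\varepsilon\phi_2).$$
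Expanding the Hecke operators into monomials writes each pair $(Z_1^\theta,Z_2)$ bilinearly in terms of finitely many admissible pairs. We fix $S$ and $K_E$ as in \S\ref{adm} for all these pairs at once.

The cycle $Z(\iota^+\theta\varepsilon\phi_1)$ has a torsion class in $H_1(Y',\partial Y';R)$. Apply Lemma \ref{L:null} to it, with $t=t_0$. The class of the resulting compact cycle $Z_c$ comes from $H_1(\partial Y',\C)$, so it is killed by $t_0$. Hence $Z_1^\theta$ is $\Sigma^+$-null. In the same way $Z_2$ is $\Sigma^-$-null.

Let $\partial^\pm Y'$ be the part of the boundary that corresponds to $\Sigma^\pm$. The kernel of $H_1(Y',\partial^+Y';R)\to H_1(Y',\partial Y';R)$ comes from $H_1(\partial^-Y',R)$, so it is killed by $t_0$. The class of $Z_1^\theta$ relative to $\partial^+Y'$ is therefore the image of $t_0^2\iota^+\theta z_1\in H_1(Y',R)$. Likewise, the class of $Z_2$ relative to $\partial^-Y'$ is the image of $t_0^2\iota^-T_{v_0}z_2$. Modulo $R$, the linking number of two such cycles is the linking pairing of these torsion classes. By \eqref{W} we obtain, for $t_1\in\T_F^S$,
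\begin{equation} \label{Fside}
\lk(t_1Z_1^\theta,Z_2)\equiv\pm\langle t_1\,t_0^4\,T_{v_0}W(T_{v_1})\,z_1,\ \theta z_2\rangle\mod R .
\end{equation}

\smallskip
\noindent{\it Linking in dimension $6$.} Write $Y_E=Y_E(K_E)$. Let $t\in\T_E^S$ kill $H_3(Y_E,\Z)$ and let $t'\in\T_E^S$ kill $H_2(Y_E,\Q)$. By \eqref{eis} there is $t''\in\T_E^S$, outside $\m_E$, that kills $H_*(\partial Y_E,\Z)$. Let $(Z(\phi_E),B)$ be attached to one of our admissible pairs. By Lemma \ref{L:null}, the cycle $t't''Z(\phi_E)$ is null with respect to the set of all cusps. The cycle $tB$ bounds a compact chain $C$ \emph{with coefficients in $R$}. By Proposition \ref{P:heat},
$$\int_0^\infty J_u\big(tt't''Z(\phi_E),B\big)\,du=\pm\,C\cdot t't''Z(\phi_E)\in R .$$
We now sum over the admissible pairs that make up $(Z_1^\theta,Z_2)$. Proposition \ref{P:global}, followed by Proposition \ref{P:heat} on $Y'$, gives
$$\lk\big(\BC(tt't'')Z_1^\theta,Z_2\big)=\pm\int_0^\infty2J_{2u}\big(\BC(tt't'')Z_1^\theta,Z_2\big)\,du\in R .$$

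So the right side of \eqref{Fside} vanishes for $t_1=\BC(tt't'')$ and every $\theta\in\Theta$. The elements $\theta z_2$ exhaust $V$, the pairing is perfect, and $\BC(t'')\,t_0^4\,T_{v_0}W(T_{v_1})$ acts invertibly on $V$. Hence $\BC(tt')z_1=0$. As $z_1$ generates $V$, we conclude that $\BC(tt')=0$ in $\mathbf T_\m$.

Finally, if $\m_E$ were not in the support of $H_*(Y_E,\Z)$, we could take $t$ and $t'$ outside $\m_E$. Then $\BC(tt')$ would be a unit of the non-zero ring $\mathbf T_\m$, a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{T:main} and \ref{T:general}}
The first assertion of Theorem \ref{T:general} follows from Theorem \ref{T:nonv} and Proposition \ref{P:final}, applied to the character $\chi\eta_i$ and to $\eta=\eta_i\eta_{i'}$. For the second, let $\Xi$ be a group of $2^N$ quadratic characters. Let $\Xi_0\subset\Xi$ consist of $1$ and of the characters for which $\m$ transfers. Take a maximal subset of $\Xi$ in which no product of two distinct elements lies in $\Xi_0$. It has at most $\tau$ elements, and its translates by $\Xi_0$ cover $\Xi$. So $|\Xi_0|\geq2^N/\tau$.

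For $d=1,2,3,7,11$ take $p=5,3,7,2,3$ respectively. Each of these primes splits in $\Q(\sqrt{-d})$. The class number is one, and the units of $F$ map onto the torsion subgroup of $\Z_p^\times$. Hence $\mathcal G=\Z_p^\times/\OO_F^\times\simeq\Z_p$ and $\tau=1$. Theorem \ref{T:nonv} applied to $1$ and $\eta$ gives a character $\chi$ such that $\chi$ and $\chi\eta$ are good. Theorem \ref{T:main} now follows from Proposition \ref{P:final}. \qed

\subsection{Comparison with other methods}
If $H_\m$ is infinite, then $\m$ is the reduction of a cusp form and the transfer of its eigenvalues follows from Langlands' base change \cite{Lan}. Our results concern the opposite case and use no lift to characteristic zero. Combes and Damm-Johnsen \cite{CD} conjecture that over the five Euclidean fields such a lift always exists at some higher level. This conjecture would imply the first assertion of Theorem \ref{T:main}, which may be viewed as evidence for it.

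We do not obtain the whole of the expected transfer, for three reasons.
\begin{itemize}
\item Multiplicity one ensures that two classes that are non-zero modulo $\m$ pair non-trivially. We do not know how to remove this hypothesis. The methods of \cite{TV} and \cite{BL} do not need it, but the first is confined to $\ell=2$ in our setting and the second does not see eigenvalues.
\item The level $K_E$ depends on auxiliary choices, and we have not tried to lower it. The counting results of \cite{BL,Lip} do control the level.
\item The restriction on $F$ in Theorem \ref{T:main} comes only from Section 3. Proposition \ref{P:final} holds over every imaginary quadratic field. A version of Theorem \ref{T:nonv} in which the restriction of $\chi$ to $\mathcal G_{\rm tors}$ could be prescribed would give the transfer to every $E$ over all these fields.
\end{itemize}

\end{document}
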